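# Sierpiński's colouring in all dimensions, with a small continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** From the consistency of ZFC alone we obtain models in which $2^{\aleph_0}$ is as large as desired and $\aleph_{n+1}\to[\aleph_1]^n_{\sigma,\,n!(n-1)!}$ for all finite $n\ge1$ and $\sigma$. In particular, $2^{\aleph_0}=\aleph_{\omega+1}$ is consistent with the Ramsey theorem for uncountable sets of reals in every dimension. Neither the number of colours nor this value of the continuum can be lowered. In the same model every $n$-place real function is covered, on an uncountable set, by $n!$ continuous functions.

## §0 Introduction

Sierpiński [Si] coloured the pairs of reals with two colours so that both occur on every uncountable set. For $n$-element sets the same idea gives $n!(n-1)!$ unavoidable colours. A problem going back to Erdős, Hajnal and Galvin asks whether these can be the only obstructions to Ramsey's theorem for uncountable sets of reals, and if so, how large the continuum must be.

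Shelah proved the consistency of a positive relation for pairs in [Sh:276]. In [Sh:288, §3] he did so in all dimensions, starting with an Erdős cardinal. In [Sh:546] the hypothesis is reduced to a Mahlo cardinal for pairs, with higher Mahlo degrees for higher dimensions, and the homogeneous sets are made larger. In all these models the large cardinal becomes the continuum.

Galvin had conjectured that $\aleph_2$ could serve in all dimensions. This is false [Sh:288, §5], and a positive relation in all dimensions requires $2^{\aleph_0}\ge\aleph_{\omega+1}$ (see [RT]). The recent preprint [Sh:1258] gives relations for pairs without large cardinals, such as $\aleph_5\to[\aleph_2]^2_{\sigma,2}$ with $2^{\aleph_0}=\aleph_6$, and announces further work on higher exponents. For triples we know of no earlier model with the continuum below the first weakly inaccessible cardinal.

We show that the bound $\aleph_{\omega+1}$ is attained and that no large cardinal is needed. The proof does not depend on the papers above. It quotes only the theorem of Blass in 0.B.

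### Preliminaries

**0.A.** In a forcing notion, $p\le q$ means that $q$ is stronger. A *tuple* is a finite sequence without repetitions, and $X^{(n)}$ is the set of $n$-tuples from $X$. A finite set of ordinals is identified with its increasing enumeration. For a tuple $u$, let $u[L]$ be its subsequence with indices in $L$. We write $s\trianglelefteq x$ when $s$ is an initial segment of $x$.

Pairs $(u,v)$ and $(u',v')$ of finite sets of ordinals are *similar* if an order isomorphism from $u\cup v$ onto $u'\cup v'$ takes $u$ to $u'$ and $v$ to $v'$. If $H$ has order type $\omega_1$, then "for almost all $u\subseteq H$" means "for all $u$ included in some final segment of $H$".

**0.B.** Blass [Bl] proved the following. If $K\subseteq{}^\omega2$ is perfect and $d$ is a continuous colouring of $[K]^n$ with finitely many colours, then $d$ takes at most $(n-1)!$ values on $[K']^n$ for some perfect $K'\subseteq K$. By colouring a set with the colours of its $n!$ enumerations, we get:

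> Every locally constant function from $K^{(n)}$ to a finite set takes at most $n!(n-1)!$ values on $K'^{(n)}$, for some perfect $K'\subseteq K$.

**Definition 0.1.** $\kappa\to[\aleph_1]^n_{\sigma,\tau}$ means that every $c:[\kappa]^n\to\sigma$ takes at most $\tau$ values on $[A]^n$ for some uncountable $A\subseteq\kappa$.

**Definition 0.2.** Functions $c_j$ $(j<\omega)$ on $[\kappa]^n$ are *continuous on* $A\subseteq\kappa$ if there are a closed $K\subseteq{}^\omega2$, an injection $\alpha\mapsto x_\alpha$ of $A$ into $K$, and locally constant functions $g_j$ on $K^{(n)}$ such that
$$c_j(\{\alpha_0,\dots,\alpha_{n-1}\})=g_j(x_{\alpha_0},\dots,x_{\alpha_{n-1}})$$
whenever $\alpha_0<\dots<\alpha_{n-1}$ are in $A$.

**Theorem 0.3.** *Assume GCH and $\operatorname{cf}(\lambda)>\aleph_1$. Some forcing notion of cardinality $\lambda$ preserves cardinals and cofinalities and forces $2^{\aleph_0}=\lambda$ together with the following, for every $n\ge1$.*

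*(a) $\aleph_{n+1}\to[\aleph_1]^n_{\sigma,\,n!(n-1)!}$ for every finite $\sigma$.*

*(b) Any countably many functions from $[\omega_{n+1}]^n$ to $\omega_1$ are continuous on some uncountable set.*

*(c) If $n\ge2$ and $\lambda\ge\aleph_{n+1}$, then for every $F:\mathbb R^n\to\mathbb R$ there are an uncountable $X\subseteq\mathbb R$ and $n!$ continuous functions on $X^{(n)}$ whose graphs cover the graph of $F\restriction X^{(n)}$.*

Taking $\lambda=\aleph_{\omega+1}$ gives the result in the abstract. Taking $\lambda=\aleph_4$ gives $2^{\aleph_0}=\aleph_4\to[\aleph_1]^3_{\sigma,12}$.

The theorem bears on two groups of questions in [Sh:546, §0].

**A.** Questions A(2) and A(3) ask for a positive relation for pairs with the continuum below $\aleph_\omega$, and on a cardinal below the continuum. For colourings of reals, clause (a) gives both in each dimension.

**B.** Question B(3) asks for continuity of $n$-place functions, the case $n=2$ being the theorem of Rabus and Shelah [RbSh:585]. Clause (c) answers it.

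## §1

With a small continuum, many colourings have to be treated on the same small sets. The forcings that add their homogeneous sets may then have a product that is not c.c.c. The large cardinal in [Sh:546] provides room to keep these forcings apart.

Here the points available to each forcing are chosen generically, by countable approximations. The chain condition comes from promises that certain predense sets stay predense. The price is that many subsets of $\omega_1$ are added, so the names of the colours can no longer be made indiscernible. We make them depend continuously on branches of a binary tree instead.

Several ingredients are borrowed. A preliminary forcing which chooses a c.c.c. forcing with small memory, and finite conditions which carry their own witnesses, come from [Sh:276], [Sh:288], [Sh:546] and [Sh:1258]. The promises are the sealing of antichains familiar from Jech's generic Suslin tree [Je]. Obtaining almost disjointness by countable approximations goes back to Baumgartner [Ba]. Claims 1.7 and 1.8 are variants of the arguments of Erdős and Rado [ER1], [ER2]; for related systems see [Sh:289] and [LH].

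**1.1 Definition.** 1) Let $I$ be a set, whose members we call *columns*. An *atom* is a pair $(i,z)\in I\times\omega_1$. A *seal* is a countable set of finite sets of atoms. An *object* is a countable set of atoms and seals.

For an object $y$ let $y(i)=\{z:(i,z)\in y\}$. We say that $y$ *lives on* $J\subseteq I$ if every atom occurring in $y$, directly or inside a seal, has its column in $J$. Let $y\restriction J$ be the largest subset of $y$ living on $J$.

2) A *frame* on $I$ assigns to each $i\in I$ a triple $(E_i,W_i,R_i)$ such that:

- (a) $\emptyset\in E_i\subseteq[\omega_1]^{<\aleph_0}$, and $R_i(e)$ is an object for every finite $e\subseteq\omega_1$;
- (b) for $e\in E_i$, $W_i(e)$ is a finite set of atoms included in $R_i(e)$, and $W_i(\emptyset)=\emptyset$;
- (c) if $e\in E_i$ and $e\cap\omega\subseteq e'\subseteq e$, then $e'\in E_i$ and $W_i(e')\subseteq W_i(e)$.

3) A set $J\subseteq I$ is *closed* if $R_i(e)$ lives on $J$ for all $i\in J$ and all $e$.

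**1.2 Definition.** Fix a frame.

1) A *condition* is a finite set $p$ of atoms such that $p(i)\in E_i$ and $W_i(p(i))\subseteq p$ for every $i$. Conditions are ordered by inclusion. For an object $r$, let $P_r$ be the set of conditions included in $r$.

2) An object $r$ is *full* if, whenever $r(i)\ne\emptyset$, we have $\omega\subseteq r(i)$ and $R_i(e)\subseteq r$ for all finite $e\subseteq r(i)$.

3) An *approximation* is a full object $r$ each of whose seals is a predense subset of $P_r$.

4) For full $r$, a set $J$ is *closed for* $r$ if $r\restriction J$ is full. Every closed $J$ is closed for $r$.

So $W_i(e)$ is what a condition must say elsewhere in order to use $e$ at $i$. Likewise $R_i(e)$ is what an approximation must contain in order to make $e$ available.

**1.3 Claim.** 1) *If $p$ is a condition and $r$ is full, then $p\cap r\in P_r$. Hence two members of $P_r$ with a common extension have one in $P_r$.*

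2) *If $p,q$ are conditions, $q$ lives on $J$ and $p\restriction J\subseteq q$, then $p\cup q$ is a condition.*

3) *Let $r$ be full and $J$ closed for $r$. A subset of $P_{r\restriction J}$ is predense in $P_{r\restriction J}$ iff it is predense in $P_r$. In particular, if $r$ is an approximation then so is $r\restriction J$.*

4) *The union of a countable directed family of approximations is an approximation.*

*Proof.* 1) If $r(i)=\emptyset$ there is nothing to check at $i$. Otherwise $e'=p(i)\cap r(i)$ includes $p(i)\cap\omega$. So $e'\in E_i$, and $W_i(e')\subseteq W_i(p(i))\cap R_i(e')\subseteq p\cap r$.

2) For each $i$, the set $(p\cup q)(i)$ equals $p(i)$ or $q(i)$.

3) Let $D$ be predense in $P_{r\restriction J}$ and let $p\in P_r$. By (1), $p\restriction J\in P_{r\restriction J}$. Extend it there to some $q$ including a member of $D$. Then $p\cup q\in P_r$ by (2). The converse follows from (1).

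4) Conditions are finite, and so are the sets $e$ in the definition of fullness. $\square_{1.3}$

**1.4 Definition/Claim.** Let $r$ be an approximation and $J$ closed for $r$. For a seal $D\in r$ and $p\in P_r$, let $D_p$ be the set of $q\in P_{r\restriction J}$ such that either

- $q$ is incompatible with $p\restriction J$, or
- $q=p'\restriction J$ for some $p'\in P_r$ which includes $p$ and a member of $D$.

The *shadow* $\operatorname{sh}(r,J)$ consists of $r\restriction J$ together with all the sets $D_p$. Then:

1) *$\operatorname{sh}(r,J)$ is an approximation.*

2) *If $r'$ is an approximation which lives on $J$ and includes $\operatorname{sh}(r,J)$, then $r\cup r'$ is an approximation.*

*Proof.* 1) If $q\in P_{r\restriction J}$ includes $p\restriction J$, then $p\cup q\in P_r$, and we can extend $p\cup q$ to include a member of $D$. So $D_p$ is dense in $P_{r\restriction J}$.

2) For each $i$, the set $(r\cup r')(i)$ equals $r(i)$ or $r'(i)$, so $r\cup r'$ is full. Its restriction to $J$ is $r'$. Hence the seals of $r'$ remain predense, by 1.3(3).

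Let $D\in r$ be a seal, let $p\in P_{r\cup r'}$, and put $p_0=p\cap r$. Since $D_{p_0}\in r'$, some $q'\in P_{r'}$ includes $p\restriction J$ and a member $q$ of $D_{p_0}$. This $q$ is compatible with $p_0\restriction J$. So $q=p'\restriction J$ for some $p'\in P_r$ including $p_0$ and a member of $D$. By 1.3(2), $p'\cup q'$ is a condition. It includes $p$ and a member of $D$. $\square_{1.4}$

**1.5 Claim.** *Assume CH and fix a frame. Let $\mathbb Q$ be the set of approximations, ordered by inclusion, and let $\dot P$ name $\bigcup\{P_r:r\in\dot G_{\mathbb Q}\}$. Then $\mathbb Q$ is $\aleph_1$-complete and $\aleph_2$-c.c., and it forces that $\dot P$ is c.c.c.*

*Proof.* Completeness is 1.3(4).

Given $\aleph_2$ approximations, we may assume that their sets of nonempty columns form a $\Delta$-system with root $J_0$. Let $J\supseteq J_0$ be closed and of size at most $\aleph_1$. Discard the at most $\aleph_1$ approximations that use a column in $J\setminus J_0$. By CH, two of the remaining ones, $r$ and $r'$, have the same restriction to $J$. Then $r\cup r'$ is full. Its restriction to the columns used by $r$ is $r$, and similarly for $r'$. By 1.3(3) it is an approximation.

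Now let $r_0$ force that $\dot B$ is a maximal antichain of $\dot P$. Using completeness, choose $r_0\subseteq r_1\subseteq\cdots$ such that every $p\in P_{r_k}$ is compatible with some $d\in P_{r_{k+1}}$ for which $r_{k+1}\Vdash d\in\dot B$. Let $r=\bigcup_k r_k$ and
$$D=\{d\in P_r:r\Vdash d\in\dot B\}.$$
Then $r\cup\{D\}$ is an approximation. It forces that $D$ is predense in $\dot P$, and hence that $\dot B=D$. $\square_{1.5}$

**1.6 Definition/Claim.** From now on assume GCH and $\operatorname{cf}(\lambda)>\aleph_1$. There are $\lambda^{\aleph_1}=\lambda$ triples $(E,W,R)$ satisfying 1.1(2) with columns in $\lambda$, and each mentions only a bounded set of columns. So we can fix a frame on $\lambda$ such that:

- (a) all the objects $R_\xi(e)$ live on $\xi$, so every ordinal is a closed set of columns;
- (b) every such triple is assigned to $\lambda$ columns.

Let $\mathbb P$ be the set of pairs $(r,p)$ with $r$ an approximation and $p\in P_r$, ordered by inclusion in both coordinates.

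*Then $\mathbb P$ has cardinality $\lambda$, preserves cardinals and cofinalities, and forces $2^{\aleph_0}=\lambda$.*

*Proof.* $\mathbb P$ is dense in $\mathbb Q*\dot P$. So 1.5 gives the preservation and the $\aleph_2$-c.c., and counting names gives $2^{\aleph_0}\le\lambda$.

Identify $\omega$ with ${}^{\omega>}2$. Consider the triple in which $E$ is the set of finite chains in ${}^{\omega>}2$ and all values of $W$ and $R$ are empty. If $\xi$ carries this triple, then $\{\xi\}\times\omega$ can be added to any approximation, by 1.3(3). Moreover any condition can be extended freely at $\xi$. By density, the $\lambda$ columns of this kind add distinct reals. $\square_{1.6}$

The next two claims are proved in the ground model.

**1.7 Claim.** *Let $n\ge1$ and let $\mathcal F$ be a family of at most $\aleph_1$ functions on $[\omega_{n+1}]^n$. There is $H_0\subseteq\omega_{n+1}$ of order type $\omega_1$ such that:*

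*(a) for any $F,G\in\mathcal F$, on some final segment of $H_0$ the truth value of $F(u)=G(v)$ depends only on the similarity type of $(u,v)$;*

*(b) every $F\in\mathcal F$ with at most $\aleph_1$ values is constant on some final segment of $H_0$.*

*Proof.* We use induction on $n$. Take $\chi$ large and $M\prec\mathcal H(\chi)$ of size $\aleph_n$, closed under sequences of length $<\aleph_n$, with $\omega_n\cup\mathcal F\subseteq M$. Let $\delta=M\cap\omega_{n+1}$. A function as in (b) has all its values in $M$.

*Case 1: $n=1$.* List $\mathcal F$ as $\langle F_\zeta:\zeta<\omega_1\rangle$. By elementarity choose increasing $h_\nu<\delta$ $(\nu<\omega_1)$ such that for all $\zeta,\eta<\nu$:

- $F_\zeta(h_\nu)=F_\eta(h_\nu)$ iff $F_\zeta(\delta)=F_\eta(\delta)$;
- if $F_\zeta(\delta)\in M$, then $F_\zeta(h_\nu)=F_\zeta(\delta)$;
- if $F_\zeta(\delta)\notin M$, then $F_\zeta(h_\nu)\ne F_\eta(h_\mu)$ for all $\mu<\nu$.

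For $\zeta,\eta<\mu<\nu$ we then have $F_\zeta(h_\mu)=F_\eta(h_\nu)$ iff $F_\zeta(\delta)=F_\eta(\delta)\in M$. So $H_0=\{h_\nu:\nu<\omega_1\}$ works.

*Case 2: $n\ge2$.* We choose increasing $\beta_i<\delta$ for $i<\omega_n$. At step $i$ let
$$Y_i=\{F(v\cup\{\delta\}):F\in\mathcal F,\ v\in[\{\beta_j:j<i\}]^{n-1}\},$$
a set of size $<\aleph_n$. By elementarity and the closure of $M$, we can choose $\beta_i$ so that
$$\pi_i:F(v\cup\{\delta\})\mapsto F(v\cup\{\beta_i\})$$
is a well defined injection on $Y_i$, fixes $Y_i\cap M$ pointwise, and maps $Y_i\setminus M$ onto a set $C_i$ disjoint from $\bigcup_{j<i}C_j$.

Code $y\in M$ by $(\beta_i,\pi_i^{-1}(y))$ if $y\in C_i$, and by $(-1,y)$ if $y$ is in no $C_i$. This coding is one-to-one.

Let $B=\{\beta_i:i<\omega_n\}$. For $F\in\mathcal F$ and $v\in[B]^{n-1}$ put $F^*(v)=F(v\cup\{\delta\})$. Let $F^0(v)\in\{0,1\}$ record whether $F^*(v)\in M$. Let $(F^1(v),F^2(v))$ be the code of $F^*(v)$ if $F^*(v)\in M$, and $(-1,F^*(v))$ otherwise. For $\beta\in B$ above $v$, the code of $F(v\cup\{\beta\})$ is then
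$$(F^1(v),F^2(v))\ \text{ if }F^*(v)\in M,\qquad(\beta,F^2(v))\ \text{ otherwise.}$$

Apply the induction hypothesis on $B$ to all the functions $F^*,F^0,F^1,F^2$ and to $v\mapsto\min v$, obtaining $H_0$. A function $F$ as in (b) satisfies $F(v\cup\{\beta\})=F^*(v)$, so (b) holds.

For (a), work in a final segment on which $F^0$ and $G^0$ are constant and (a) holds for the finitely many auxiliary functions involved. Compare the codes of $F(v\cup\{\beta\})$ and $G(v'\cup\{\beta'\})$. Each comparison is directly decided by the similarity type, except one of the form $\beta=G^1(v')$ or its mirror image. For that one, write $\beta=\min v''$, where $v''$ consists of $\beta$ and $n-2$ elements of $H_0$ above everything in sight. The similarity type of $(v'',v')$ decides the comparison, and it is determined by the given type. $\square_{1.7}$

**1.8 Claim.** *In 1.7, let $H$ consist of the elements of $H_0$ whose index in $H_0$ is a nonzero limit ordinal. We can assign to each $F\in\mathcal F$ a set $L_F\subseteq n$ and a function $\gamma_F$ on $[H]^{|L_F|}$, called the form of $F$, such that:*

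*(a) $F(u)=\gamma_F(u[L_F])$ for almost all $u\subseteq H_0$ with $u[L_F]\subseteq H$;*

*(b) for any countable set of forms, the map $(\gamma,w)\mapsto\gamma(w)$ is one-to-one when $\gamma$ ranges over this set and $w$ over the subsets of some final segment of $H$ of the appropriate size;*

*(c) if $G(u)$ is a function of $F(u)$, then $L_G\subseteq L_F$.*

*Proof.* We work in final segments on which 1.7(a) holds for the functions at hand. Let $L_F$ be the set of $l<n$ such that changing only $u_l$ changes $F(u)$. By 1.7(a) this does not depend on the instance, and (c) is clear.

Two sets which agree on $L_F$ can be connected, through their coordinatewise maximum, by changes of single coordinates outside $L_F$. So $F(u)$ depends only on $u[L_F]$. There are infinitely many elements of $H_0$ between any two elements of $H$. Hence almost every $w\in[H]^{|L_F|}$ has the form $u[L_F]$ with $u$ in any prescribed final segment of $H_0$. Thus $F$ induces a function of $w$.

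Suppose $F(u)=G(v)$. We claim that $u[L_F]=v[L_G]$. Passing to a similar pair, assume $u,v\subseteq H$. Suppose $l\in L_F$ and $u_l\notin v[L_G]$. If $u_l\in v$, first move this element of $v$ up by two places in $H_0$, which does not change $G(v)$. Now move $u_l$ up by one place. This preserves the similarity type of the pair, so it does not change $F(u)$. That contradicts $l\in L_F$. The claim follows by symmetry.

If there is one pair with $F(u)=G(v)$, then almost every $w\subseteq H$ of the right size equals $u'[L_F]=v'[L_G]$ for some pair $(u',v')$ similar to it. So, on a final segment, the functions induced by $F$ and $G$ are one-to-one and are either equal or have disjoint ranges. Choose one representative from each class of eventually equal induced functions, and let these be the forms. $\square_{1.8}$

**1.9 Theorem.** *The following holds in $V^{\mathbb P}$. Let $n\ge1$ and let $c_j:[\omega_{n+1}]^n\to\omega_1$ for $j<\omega$, where $c_0$ has finite range. Then there is $A$ of order type $\omega_1$ such that the $c_j$ are continuous on $A$ and $c_0$ takes at most $n!(n-1)!$ values on $[A]^n$.*

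*Proof.* Let $\kappa=\omega_{n+1}$, and fix $(r^0,p^0)\in\mathbb P$ and names $\dot c_j$. After extending the condition and modifying the names, we may assume that every condition forces $\dot c_j:[\kappa]^n\to\omega_1$ and $\operatorname{Rang}(\dot c_0)\subseteq\sigma$, for a fixed $\sigma<\omega$. We shall find an extension of $(r^0,p^0)$ forcing the conclusion.

**Stage A: Formal columns.**

Let $M\prec\mathcal H(\chi)$ have size $\aleph_1$, be closed under $\omega$-sequences, and contain the frame and the data above. Apply 1.7 and 1.8 to the family $\mathcal F$ of all functions in $M$ with domain $[\kappa]^n$, obtaining $H_0$ and $H$. Let $\mathcal F_0$ consist of the members of $\mathcal F$ with values in $\lambda$, and let $\Gamma$ be the set of their forms.

For a finite set $S$ of *labels*, let $I_S$ be the set of pairs $(\gamma,\bar s)$, where $\gamma\in\Gamma$ and $\bar s$ is a tuple from $S$ whose length is the arity of $\gamma$. These are the *formal columns*. The labels are not ordered, so all orderings of a set of labels occur side by side.

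For a tuple $\bar s$ of any length put
$$J(\bar s)=\{(\gamma,\bar s')\in I_S:\bar s'\text{ is a subsequence of }\bar s\}.$$
If $\bar s$ has length $n$, put also
$$J^*(\bar s)=\{(\gamma_F,\bar s[L_F]):F\in\mathcal F_0\}\subseteq J(\bar s).$$

Let $y$ be an object over $I_S$, and let $v\subseteq H$ have the same length as $\bar s$. Let $y\langle\bar s\mapsto v\rangle$ be the object over $\lambda$ obtained from $y\restriction J(\bar s)$ by replacing each column $(\gamma,\bar s[L])$ with $\gamma(v[L])$. By 1.8(b), on any countable set of columns this substitution is one-to-one for almost all $v$.

$(*)_1$ *Let $\bar s$ have length $n$. For every function $Y\in M$ from $[\kappa]^n$ to objects over $\lambda$ there is an object $y$ living on $J^*(\bar s)$ such that $y\langle\bar s\mapsto u\rangle=Y(u)$ for almost all $u\in[H]^n$. Conversely, every $y$ living on $J^*(\bar s)$ arises in this way.*

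[Why? Choose $G_k\in\mathcal F_0$ $(k<\omega)$ in $M$ such that the $G_k(u)$ include all the columns occurring in $Y(u)$. Replacing each column by its first index turns $Y(u)$ into an object over $\omega$. There are only $\aleph_1$ of these, so by 1.7(b) we almost always get the same one. In it, replace $k$ with $(\gamma_{G_k},\bar s[L_{G_k}])$. The converse holds because $M$ is closed under $\omega$-sequences.]

$(*)_2$ *There is a frame on $I_S$ with the following property. For each $i=(\gamma,\bar s)$ and each finite $e\subseteq\omega_1$, the object $R_i(e)$ lives on $J(\bar s)$, and for almost all $w\subseteq H$:*
$$e\in E_i\iff e\in E_{\gamma(w)},\qquad R_i(e)\langle\bar s\mapsto w\rangle=R_{\gamma(w)}(e),$$
*and $W_i(e)\langle\bar s\mapsto w\rangle=W_{\gamma(w)}(e)$ when $e\in E_i$. The sets $J(\bar s)$, $J^*(\bar s)$ and $I_{S'}$ (for $S'\subseteq S$) are closed. Injections between sets of labels preserve these frames.*

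[Why? Let $\gamma=\gamma_F$. The truth value of $e\in E_{F(u)}$ is almost constant, by 1.7(b). Apply the proof of $(*)_1$ to $R_{F(u)}(e)$ and to $W_{F(u)}(e)$, choosing the $G_k(u)$ to depend only on $F(u)$. By 1.8(c), $L_{G_k}\subseteq L_F$. So the resulting formal objects mention only labels in the positions $L_F$, and we rename these labels as $\bar s$. The equations follow from 1.8(a), since almost every $w$ is some $u[L_F]$. They determine the formal data uniquely, so the choice of $F$ does not matter. As we may use any $F\in\mathcal F_0$ of form $\gamma$, and the $G_k$ are in $\mathcal F_0$, the sets $J^*(\bar s)$ are closed. The clauses of 1.1(2) transfer because substitution is almost always one-to-one.]

A single object involves only countably many instances of $(*)_2$. Therefore:

$(*)_3$ *Let $y$ live on $J(\bar s)$. For almost all $v$, substitution is an isomorphism from $P_y$ onto $P_{y\langle\bar s\mapsto v\rangle}$, and $y$ is an approximation iff $y\langle\bar s\mapsto v\rangle$ is.*

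Applying $(*)_1$ to constant functions gives formal copies of $r^0$ and $p^0$. They live on the columns of arity $0$, and we keep the same names for them.

**Stage B: A tree of approximations.**

A *formal pair* is a pair $(r,p)$, where $r$ is an approximation over some $I_S$ and $p\in P_r$. It *gives $\bar s\in S^{(n)}$ the $j$-th colour $\iota$* if
$$\big(r\langle\bar s\mapsto u\rangle,\ p\langle\bar s\mapsto u\rangle\big)\Vdash_{\mathbb P}\dot c_j(u)=\iota\quad\text{for almost all }u\in[H]^n.$$
The colour is unique, and it persists when the pair is extended.

$(*)_4$ *For any $\bar s\in S^{(n)}$ and $j<\omega$, every formal pair has an extension which gives $\bar s$ a $j$-th colour.*

[Why? Let $J=J^*(\bar s)$. By $(*)_1$, the pair $(\operatorname{sh}(r,J),p\restriction J)$ is represented by a function in $M$. By $(*)_3$, almost all its values are in $\mathbb P$. Working in $M$, extend each value which lies in $\mathbb P$ so as to decide $\dot c_j(u)$. By $(*)_1$ and $(*)_3$, these extensions are almost always the instances of one formal pair $(r',p')$ living on $J$. This pair extends $(\operatorname{sh}(r,J),p\restriction J)$. By 1.7(b), the decided value is almost constant. Now $(r\cup r',p\cup p')$ is a formal pair by 1.4(2) and 1.3(2), and it is as required.]

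Let $\pi:S'\to S$ be onto. For an object $y$ over $I_S$, let $\pi^*y$ be the union of the copies of $y$ under all right inverses of $\pi$. Its column $(\gamma,\bar s')$ has the same content as the column $(\gamma,\pi\bar s')$ of $y$ if $\pi$ is one-to-one on $\bar s'$, and it is empty otherwise. Hence $\pi^*$ takes conditions to conditions and full objects to full objects. By 1.3(3) it takes approximations to approximations. Below, $\pi$ is always restriction of binary sequences.

Choose approximations $\rho_m$ with set of labels ${}^m2$, for $m<\omega$, such that:

- (i) $r^0\subseteq\rho_0$ and $\pi^*\rho_m\subseteq\rho_{m+1}$;
- (ii) for all $p\in P_{\rho_m}$, $\bar s\in({}^m2)^{(n)}$ and $j<\omega$, there is $p'\supseteq p$ in $P_{\rho_m}$ such that $(\rho_m,p')$ gives $\bar s$ a $j$-th colour;
- (iii) if $\bar s$ is a nonempty tuple from ${}^m2$ and $\bar s^-$ is $\bar s$ without its last term, then $\operatorname{sh}(\rho_m\restriction J(\bar s),J(\bar s^-))\subseteq\rho_m$.

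To get (ii), use $(*)_4$ countably many times, with bookkeeping and 1.3(4). Then close under (iii) in $\omega$ steps. This adds only seals, which are predense by 1.4(1) and 1.3(3), so it preserves (ii).

**Stage C: Choosing the colours.**

A *pattern* is a triple $t=(m_t,S_t,q_t)$ such that:

- $S_t$ is a nonempty subset of ${}^{m_t}2$, whose members are the *leaves* of $t$;
- $p^0\subseteq q_t\in P_{\rho_{m_t}}$, and $q_t$ lives on $I_{S_t}$;
- $(\rho_{m_t},q_t)$ gives every $\bar s\in S_t^{(n)}$ a $j$-th colour, for every $j\le|S_t|$.

Put $t\le t'$ if $m_t\le m_{t'}$, restriction $\pi$ maps $S_{t'}$ onto $S_t$, and $\pi^*q_t\subseteq q_{t'}$. In this case a tuple on which $\pi$ is one-to-one inherits the colours of its restriction. The extension is *simple* if $\pi$ is one-to-one. It is *splitting* if every leaf of $t$ has at least two preimages.

The patterns form a countable partial order, nonempty by (ii). We note three facts.

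$(*)_5$ *(a) If $S\subseteq{}^m2$ restricts bijectively onto $S_t$, and $q\in P_{\rho_m}$ lives on $I_S$ and includes $\pi^*q_t$, then $(m,S,q)$ is a simple extension of $t$.*

*(b) Every pattern has a splitting extension.*

*(c) For nonempty $S\subseteq S_t$, the triple $t\restriction S=(m_t,S,q_t\restriction I_S)$ is a pattern. Every simple extension of $t\restriction S$ is a restriction of a simple extension of $t$.*

[Why? Clause (a) holds because colours are inherited. For (b), let $S$ consist of both successors of each leaf, extend $\pi^*q_t$ by finitely many uses of (ii), and restrict to $I_S$. For (c), prolong the other leaves arbitrarily and use 1.3(2) and clause (a).]

We need a family of patterns with few colours which nevertheless tolerates every simple extension.

$(*)_6$ *There are $C\subseteq\sigma$ with $|C|\le n!(n-1)!$ and a nonempty set $T$ of patterns such that:*

*(a) all $0$-th colours given by members of $T$ belong to $C$;*

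*(b) $T$ is closed under simple extensions;*

*(c) every member of $T$ has a splitting extension in $T$.*

To prove this, consider each $C\subseteq\sigma$ of size at most $n!(n-1)!$. Let $T^0_C$ be the set of patterns all of whose $0$-th colours are in $C$. Let $T_C^{\zeta+1}$ be the set of $t\in T^\zeta_C$ such that every simple extension of $t$ has a splitting extension in $T^\zeta_C$. Take intersections at limits. By induction, each $T_C^\zeta$ is closed under simple extensions. If one of these sequences stabilizes at a nonempty set, we are done.

Suppose not. Then each $t\in T_C^0$ has a *$C$-rank*, the largest $\zeta$ with $t\in T_C^\zeta$. Call $t$ *$C$-critical* if either $t\notin T_C^0$, or every splitting extension of $t$ in $T_C^0$ has smaller $C$-rank than $t$. Simple extensions do not change membership in $T^0_C$ and do not decrease rank. So every pattern has a $C$-critical simple extension, and simple extensions of $C$-critical patterns are $C$-critical.

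Using $(*)_5$, choose patterns $t^0\le t^1\le\cdots$, each a splitting extension of the previous one, such that every restriction $t^k\restriction S$ is $C$-critical for every $C$. At each step there are finitely many demands, and they are met one after another by simple extensions.

The set
$$K=\{x\in{}^\omega2:x\restriction m_{t^k}\in S_{t^k}\text{ for all }k\}$$
is perfect, and the $0$-th colours define a locally constant function from $K^{(n)}$ to $\sigma$. By 0.B there is a perfect $K'\subseteq K$ on which this function has range $C$, with $|C|\le n!(n-1)!$.

Let $S^k=\{x\restriction m_{t^k}:x\in K'\}$. Each $t^k\restriction S^k$ lies in $T_C^0$ and is $C$-critical. Since $K'$ is perfect, $t^l\restriction S^l$ is a splitting extension of $t^k\restriction S^k$ for all large $l$. This gives an infinite descending sequence of ranks, a contradiction. So $(*)_6$ holds. Fix such $C$ and $T$.

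**Stage D: The column that adds the homogeneous set.**

Let $\Gamma_0$ be the countable set of forms occurring in the $\rho_m$. Fix one final segment of $H$ which witnesses all of the following:

- 1.8(b) for $\Gamma_0$;
- $(*)_3$ for every $\rho_m\restriction J(\bar s)$;
- every true statement of the form "$(\rho_m,q)$ gives $\bar s$ the $j$-th colour $\iota$".

List this segment in increasing order as $\langle h_\alpha:\omega\le\alpha<\omega_1\rangle$. We call the indices $\alpha$ *points*. We write $\alpha$ for $h_\alpha$ in substitutions and in the arguments of $\gamma$ and $\dot c_j$.

By CH, choose distinct $x_\alpha\in{}^\omega2$, one for each point, forming a Luzin set. Thus every nonempty open set contains uncountably many $x_\alpha$, and every dense open set contains all but countably many.

Let $v$ be a finite set of points. It is *separated at $m$* if $\bar s=\langle x_\alpha\restriction m:\alpha\in v\rangle$ has no repetitions. In that case put
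$$\rho[v,m]=\rho_m\langle\bar s\mapsto v\rangle.$$
It *fits* a pattern $t$ if it is separated at $m_t$ and the terms of $\bar s$ are leaves of $t$. In that case put
$$q_t[v]=q_t\langle\bar s\mapsto v\rangle\in P_{\rho[v,m_t]}.$$
The following is immediate from the construction.

$(*)_7$ *The approximations $\rho[v,m]$ increase with $v$ and $m$, and the conditions $q_t[v]$ increase with $v$ and $t$. They live on the columns $\gamma(w)$ with $\gamma\in\Gamma_0$ and $w\subseteq v$. In the column $\gamma(w)$ they agree with $\rho[w,m]$ and $q_t[w]$ respectively.*

For a countable set $U$ of points, let $\rho[U]$ be the union of all $\rho[v,m]$ with $v\subseteq U$. It is an approximation by 1.3(4).

The set $T$ is countably infinite, and we identify it with $\omega$. So a finite $e\subseteq\omega_1$ consists of the patterns $e\cap\omega$ and the points $e\setminus\omega$. Define a triple $(E,W,R)$ as follows.

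- A nonempty $e$ is in $E$ iff $e\cap\omega$ is a nonempty chain of patterns and $e\setminus\omega$ fits its last member $t$. In that case $W(e)=q_t[e\setminus\omega]$.
- $\emptyset\in E$ and $W(\emptyset)=\emptyset$.
- $R(e)=\rho[e\setminus\omega]$.

This triple satisfies 1.1(2). By 1.6 it is assigned to some column $\xi$, and all the $\rho[U]$ live on $\xi$.

For a condition $p$ with $p(\xi)\ne\emptyset$, let $t(p)$ be its last pattern and $a(p)$ its set of points in column $\xi$. A leaf of $t(p)$ is *free in $p$* if it is not an initial segment of any $x_\beta$ with $\beta\in a(p)$.

The next fact says that what a condition knows about its points can be absorbed into the pattern.

$(*)_8$ *Let $p$ be a condition with $t(p)=t$ and $a(p)=a$. Suppose that $S\subseteq{}^m2$ restricts bijectively onto $S_t$ and contains $x_\beta\restriction m$ for all $\beta\in a$. Then there is $t'\ge t$ in $T$ with set of leaves $S$ such that*
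$$q_{t'}[a]=p\cap\rho[a,m].$$
*Consequently $p\cup\{(\xi,t')\}$ is a condition.*

[Why? Let $\bar s=\langle x_\beta\restriction m:\beta\in a\rangle$. By 1.3(1), $p\cap\rho[a,m]$ is a condition. So it equals $q\langle\bar s\mapsto a\rangle$ for some $q\in P_{\rho_m}$ living on $J(\bar s)$. It includes $q_t[a]$, so $q$ includes $(\pi^*q_t)\restriction J(\bar s)$. By 1.3(2) and $(*)_5$(a), $t'=(m,S,q\cup\pi^*q_t)$ is a simple extension of $t$. By $(*)_6$(b) it lies in $T$.]

Let $r^1=\rho[\emptyset]\cup(\{\xi\}\times\omega)$. It is an approximation by 1.3(3). For $m<\omega$, let $D^m$ be the set of $p\in P_{r^1}$ such that either

- no condition extending $p$ has an atom in column $\xi$, or
- $m_{t(p)}>m$, and for each leaf $s$ of $t(p)$, at least two leaves of $t(p)$ extend $s\restriction m$.

We check that $D^m$ is dense in $P_{r^1}$. Suppose $p$ is not of the first kind. By 1.3(1) we may assume $p(\xi)\ne\emptyset$. Applying $(*)_8$ at a sufficiently high level gives $t'\ge t(p)$ in $T$ with $m_{t'}\ge m$ and $q_{t'}[\emptyset]=p\restriction\xi$. Let $t''\in T$ be a splitting extension of $t'$. Then $p\cup\{(\xi,t'')\}\cup q_{t''}[\emptyset]$ belongs to $D^m$.

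Fix any $t^*\in T$ and put
$$r^*=r^1\cup\{D^m:m<\omega\},\qquad p^*=\{(\xi,t^*)\}\cup q_{t^*}[\emptyset].$$
Then $(r^*,p^*)\in\mathbb P$ extends $(r^0,p^0)$. This will be the required condition.

$(*)_9$ *Let $r\supseteq r^*$ be an approximation, let $p\in P_r$, and let $s$ be a leaf of $t(p)$. Then some extension of $p$ in $P_r$ has a free leaf extending $s$.*

[Why? Let $m=m_{t(p)}$, and let $p'\in P_r$ include $p$ and a member of $D^m$. At least two leaves of $t(p')$ extend $s$. Let $p''$ consist of $p$, of $p'\restriction\xi$, and of the patterns of $p'$ in column $\xi$. It is a condition, by 1.1(2)(c) and 1.6(a), and $a(p'')=a(p)$. At most one $\beta\in a(p)$ has $s\trianglelefteq x_\beta$. So one of the two leaves is free in $p''$.]

**Stage E: Adding a point preserves all seals.**

This is the main step.

$(*)_{10}$ *Let $r\supseteq r^*$ be an approximation and $U=r(\xi)\setminus\omega$. For every sufficiently large point $\alpha$,*
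$$r^\alpha=r\cup\rho[U\cup\{\alpha\}]\cup\{(\xi,\alpha)\}$$
*is an approximation.*

We first say how large $\alpha$ must be. Let
$$Z_\alpha=\{\gamma(w):\gamma\in\Gamma_0,\ w\ne\emptyset,\ \max w=\alpha\}.$$
These sets of columns are pairwise disjoint.

Consider any $p_1\in P_r$ with a free leaf $s$, and any seal $D\in r$. Let $O(p_1,s,D)$ be the set of $x\in{}^\omega2$ such that either $x$ does not extend $s$, or $x$ extends a free leaf of some $p_2\in P_r$ which includes $p_1$ and a member of $D$.

This set is open, and we check that it is dense. Let $\tau$ be a finite sequence extending $s$. Since $s$ is free, $(*)_8$ gives an extension of $p_1$ in $P_r$ having $\tau$ as a leaf. Extend further to include a member of $D$, and then use $(*)_9$ to get a free leaf above $\tau$.

There are only countably many sets $O(p_1,s,D)$. So every sufficiently large $\alpha$ satisfies:

- $\alpha$ is above $U$;
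- $r$ has no atom in the columns $Z_\alpha$;
- $x_\alpha$ belongs to every $O(p_1,s,D)$.

Fix such an $\alpha$. Since $r$ is full, $\rho[U]\subseteq r$. So by $(*)_7$, the atoms of $r^\alpha\setminus r$ other than $(\xi,\alpha)$ lie in the columns $Z_\alpha$.

*Step 1: $r^-=r\cup\rho[U\cup\{\alpha\}]$ is an approximation.*

Let $v\subseteq U$ be finite, with $v\cup\{\alpha\}$ separated at $m$, and let $J=\lambda\setminus Z_\alpha$. The restriction of $\rho[v\cup\{\alpha\},m]$ to $J$ is $\rho[v,m]$. By (iii), its shadow on $J$ is also included in $\rho[v,m]$, hence in $r$. As $r$ lives on $J$, 1.4(2) shows that $r\cup\rho[v\cup\{\alpha\},m]$ is an approximation. Now $r^-$ is the directed union of these.

*Step 2: reduction to the seals of $r$.*

The object $r^\alpha$ is full, by the definition of $R_\xi$. The seals of $\rho[U\cup\{\alpha\}]$ live on $\xi$, and $r^\alpha\restriction\xi=r^-\restriction\xi$. So they are predense in $P_{r^\alpha}$, by 1.3(3).

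It remains to show that each $p\in P_{r^\alpha}$ is compatible with a member of each seal $D\in r$. If $(\xi,\alpha)\notin p$, this follows from Step 1. So assume $a(p)=a\cup\{\alpha\}$ with $a\subseteq U$.

*Step 3: recording what $p$ says about $\alpha$.*

Choose a finite $v$ with $a\subseteq v\subseteq U$, and choose $m\ge m_{t(p)}$ so large that $v\cup\{\alpha\}$ is separated at $m$, that $2^{m-m_{t(p)}}>|v|$, and that
$$p\restriction Z_\alpha\subseteq\rho[v\cup\{\alpha\},m].$$
Choose $S\subseteq{}^m2$ which restricts bijectively onto $S_{t(p)}$, contains $x_\beta\restriction m$ for $\beta\in a\cup\{\alpha\}$, and omits $x_\beta\restriction m$ for $\beta\in v\setminus a$.

By $(*)_8$ there is $t'\ge t(p)$ in $T$ with set of leaves $S$ such that
$$q_{t'}[a\cup\{\alpha\}]=p\cap\rho[a\cup\{\alpha\},m].\tag{$\oplus$}$$
Let $p_1=(p\cup\{(\xi,t')\})\cap r$. Then $p_1\in P_r$, and $s=x_\alpha\restriction m$ is a free leaf of $p_1$.

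Since $x_\alpha\in O(p_1,s,D)$, there is $p_2\in P_r$ which includes $p_1$ and a member of $D$, and such that $x_\alpha$ extends a free leaf of $p_2$. Let $t''=t(p_2)$ and $b=a(p_2)$. Then $b\cup\{\alpha\}$ fits $t''$. Also $b\cap v=a$, because $t''\ge t'$ and $S$ omits $x_\beta\restriction m$ for $\beta\in v\setminus a$.

*Step 4: amalgamation.*

Put $q=q_{t''}[b\cup\{\alpha\}]$ and $p_3=p\cup p_2\cup q$. We check, column by column, that $p_3$ is a condition.

- At $\xi$ we have $p_3(\xi)=p_2(\xi)\cup\{\alpha\}\in E_\xi$, and the required witness is $q$.
- At $i\notin Z_\alpha\cup\{\xi\}$ we have $p(i)\subseteq p_1(i)\subseteq p_2(i)$ and $q(i)=q_{t''}[b](i)\subseteq p_2(i)$. So $p_3(i)=p_2(i)$.
- At $i=\gamma(w)\in Z_\alpha$ we have $p_2(i)=\emptyset$. If $p(i)$ or $q(i)$ is empty, then $p_3(i)$ equals the other one. If both are nonempty, then
$$w\subseteq(v\cup\{\alpha\})\cap(b\cup\{\alpha\})=a\cup\{\alpha\}.$$
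By $(*)_7$ and $(\oplus)$ we get $p(i)=q_{t'}[a\cup\{\alpha\}](i)\subseteq q(i)$. So $p_3(i)=q(i)$.

Thus in every column other than $\xi$, the set $p_3$ agrees with one of the conditions $p,p_2,q$, and therefore includes the required witness. So $p_3\in P_{r^\alpha}$, and it includes $p$ and a member of $D$. This proves $(*)_{10}$.

**Stage F: The generic set.**

Let $G\subseteq\mathbb P$ be generic with $(r^*,p^*)\in G$. Let $A$ be the union of the sets $a(p)$, for $(r,p)\in G$ with $p(\xi)\ne\emptyset$.

We first show that $A$ is uncountable. Let $(r,p)\ge(r^*,p^*)$. By $(*)_9$ we may assume that $p$ has a free leaf $s$. There are arbitrarily large $\alpha$ as in Stage E with $s\trianglelefteq x_\alpha$. For such $\alpha$, the pair
$$\big(r^\alpha,\ p\cup\{(\xi,\alpha)\}\cup q_{t(p)}[a(p)\cup\{\alpha\}]\big)$$
belongs to $\mathbb P$, extends $(r,p)$, and puts $\alpha$ into $A$. By density, $A$ is unbounded in $\omega_1$.

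The patterns $t(p)$ for $(r,p)\in G$ form a chain in $T$. Their numbers of leaves are unbounded, since $A$ is infinite. Let $K$ be the closed set of all $x$ such that $x\restriction m_t\in S_t$ for every $t$ in this chain. Then $x_\alpha\in K$ for all $\alpha\in A$.

For $\bar y\in K^{(n)}$ and $j<\omega$, take $t$ in the chain with $|S_t|\ge j$ such that the terms of $\bar y$ have distinct restrictions to $m_t$. Let $g_j(\bar y)$ be the $j$-th colour which $t$ gives to this tuple of restrictions. Since colours are inherited, $g_j$ is well defined and locally constant. By $(*)_6$(a), $g_0$ takes its values in $C$.

Finally let $u\in[A]^n$ and $j<\omega$. Choose $(r,p)\in G$ with $u\subseteq a(p)$ and $|a(p)|\ge j$, and let $t=t(p)$. Since $r$ is full and $p$ is a condition,
$$\rho[u,m_t]\subseteq r\qquad\text{and}\qquad q_t[u]\subseteq p.$$
By the choice of the final segment in Stage D, the pair $(\rho[u,m_t],q_t[u])$ forces $\dot c_j(u)$ to be the $j$-th colour which $t$ gives to $\langle x_\alpha\restriction m_t:\alpha\in u\rangle$. Hence $c_j(u)=g_j(\langle x_\alpha:\alpha\in u\rangle)$. So $\{h_\alpha:\alpha\in A\}$ is as required. $\square_{1.9}$

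**1.10 Conclusion.** *Theorem 0.3 holds.*

*Proof.* Use the forcing $\mathbb P$ of 1.6. Clauses (a) and (b) follow from 1.9.

For (c), work in $V^{\mathbb P}$. Fix distinct reals $y_\alpha$ $(\alpha<\omega_{n+1})$ and a continuous surjection $\phi:{}^\omega\omega\to\mathbb R$. For $u\in[\omega_{n+1}]^n$ and a permutation $\tau$ of $n$, choose $z_\tau(u)\in{}^\omega\omega$ with
$$\phi(z_\tau(u))=F(y_{u_{\tau(0)}},\dots,y_{u_{\tau(n-1)}}).$$
Let $c_0$ be constant, let $c_1(u)$ be the least integer above $1/|y_{u_0}-y_{u_1}|$, and let the other $c_j$ list all the functions $u\mapsto z_\tau(u)(k)$. Take $A,K,x_\alpha,g_j$ from 1.9, and put $X=\{y_\alpha:\alpha\in A\}$.

We claim that $y_\alpha\mapsto x_\alpha$ is continuous on $X$. Let $m$ be so large that at least $n$ sequences of length $m$ are each extended by uncountably many $x_\alpha$ with $\alpha\in A$. The tuples in $K^{(n)}$ whose terms have distinct restrictions to $m$ form a compact set, so $g_1$ takes finitely many values there.

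Any $\alpha<\beta$ in $A$ with $x_\alpha\restriction m\ne x_\beta\restriction m$ are the first two elements of some $u\in[A]^n$ whose image lies in this compact set. Hence $|y_\alpha-y_\beta|$ has a positive lower bound depending only on $m$. This proves the claim.

It follows that for each $\tau$ there is a continuous $\tilde z_\tau:X^{(n)}\to{}^\omega\omega$ such that $\tilde z_\tau(y_{u_0},\dots,y_{u_{n-1}})=z_\tau(u)$ for all $u\in[A]^n$. The $n!$ functions
$$F_\tau(a_0,\dots,a_{n-1})=\phi\big(\tilde z_\tau(a_{\tau^{-1}(0)},\dots,a_{\tau^{-1}(n-1)})\big)$$
are continuous on $X^{(n)}$ and cover $F$ there. $\square_{1.10}$

We finish with the ZFC facts which show how far the theorem is sharp. None of them is new in substance.

**1.11 Fact.** 1) *If $\aleph_1\le\kappa\le2^{\aleph_0}$, then the number $n!(n-1)!$ in $\kappa\to[\aleph_1]^n_{\sigma,\,n!(n-1)!}$ cannot be lowered, for $\sigma\ge n!(n-1)!$.*

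2) *There is $d_n:[\omega_n]^n\to\omega_1$ which is continuous on no uncountable set. So $\omega_{n+1}$ is optimal in 0.3(b).*

3) *If for every $n$ there is a finite $\sigma$ with $2^{\aleph_0}\to[\aleph_1]^n_{\sigma+1,\sigma}$, then $2^{\aleph_0}\ge\aleph_{\omega+1}$.*

*Proof.* 1) Fix distinct $y_\alpha\in{}^\omega2$ for $\alpha<\kappa$. Colour $u$ by the permutation which sorts its $y_\alpha$ lexicographically, together with the order of the $n-1$ levels at which lexicographic neighbours split (break ties by position).

Let $A$ have order type $\omega_1$. The nodes extended by uncountably many $y_\alpha$ with $\alpha\in A$ form a perfect tree. In it we can find $n$ incomparable nodes with any prescribed order of splitting. Above these nodes we can pick elements of $A$ in any prescribed order. So all $n!(n-1)!$ colours occur.

2) Let $d_1(\{\alpha\})=\alpha$. For $\beta<\omega_{n+1}$ fix an injection $f_\beta:\beta\to\omega_n$, and put $d_{n+1}(v\cup\{\beta\})=d_n(f_\beta''v)$ for $v\subseteq\beta$.

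If $A_0,\dots,A_{n-1}$ are disjoint two-element sets, then $d_n$ is not constant on their transversals. This follows by induction, considering the transversals through the largest element of $\bigcup_lA_l$.

Suppose $d_n$ were continuous on a set of order type $\omega_1$. Take $n$ distinct condensation points of the $x_\alpha$, and disjoint neighbourhoods of them on whose product the function $g$ of 0.2 is constant. From these neighbourhoods we could pick two-element sets $A_0<\dots<A_{n-1}$, contradicting the previous paragraph.

3) Raghavan and Todorcevic [RT] proved the following. For a Hausdorff space $Y$ of size $\aleph_k$ and a finite $l\ge1$, some colouring of $[Y]^{k+2}$ with $l$ colours takes all colours on every subspace homeomorphic to the rationals. Every uncountable set of reals contains such a subspace. So $2^{\aleph_0}\ne\aleph_k$ for all finite $k$, and $2^{\aleph_0}\ne\aleph_\omega$ by König's theorem. $\square_{1.11}$

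**1.12 Remark.** 1) We do not determine whether $\aleph_{n+1}$ can be lowered in 0.3(a). By [RT], it cannot be lowered to $\aleph_{n-2}$ when $\aleph_{n-2}\le2^{\aleph_0}$. For $n=2,3,4$ it cannot be lowered to $\aleph_{n-1}$, by the ZFC relations $\aleph_{n-1}\nrightarrow[\aleph_1]^n_{\aleph_0}$ of [To1], [To2] and [TZ] respectively. By 1.11(2), a proof for $\aleph_n$ could not go through the full statement of 1.9.

2) Our homogeneous sets have size $\aleph_1$. Unlike [Sh:546], we do not treat larger sets or $2^\mu$ for uncountable $\mu$, and we do not claim any form of Martin's axiom.

## References

[Ba] J. E. Baumgartner, Almost-disjoint sets, the dense set problem and the partition calculus, *Ann. Math. Logic* 9 (1976), 401–439.

[Bl] A. Blass, A partition theorem for perfect sets, *Proc. Amer. Math. Soc.* 82 (1981), 271–277.

[ER1] P. Erdős and R. Rado, A combinatorial theorem, *J. London Math. Soc.* 25 (1950), 249–255.

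[ER2] P. Erdős and R. Rado, A partition calculus in set theory, *Bull. Amer. Math. Soc.* 62 (1956), 427–489.

[Je] T. Jech, Non-provability of Souslin's hypothesis, *Comment. Math. Univ. Carolinae* 8 (1967), 291–305.

[LH] C. Lambie-Hanson, Higher-dimensional Delta-systems, *Order* 40 (2023).

[RbSh:585] M. Rabus and S. Shelah, Covering a function on the plane by two continuous functions on an uncountable square – the consistency, *Ann. Pure Appl. Logic* 103 (2000), 229–240.

[RT] D. Raghavan and S. Todorcevic, Galvin's problem in higher dimensions, *Proc. Amer. Math. Soc.* 151 (2023); arXiv:2204.01799.

[Sh:276] S. Shelah, Was Sierpiński right? I, *Israel J. Math.* 62 (1988), 355–380.

[Sh:288] S. Shelah, Strong partition relations below the power set: consistency; was Sierpiński right? II, in *Sets, Graphs and Numbers*, Colloq. Math. Soc. János Bolyai 60 (1992); arXiv:math/9201244.

[Sh:289] S. Shelah, Consistency of positive partition theorems for graphs and models, in *Set Theory and its Applications*, Lecture Notes in Math. 1401 (1989), 167–193.

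[Sh:546] S. Shelah, Was Sierpiński right? IV, *J. Symbolic Logic* 65 (2000), 1031–1054; arXiv:math/9712282.

[Sh:1258] S. Shelah, Consistency of square bracket partition relation, arXiv:2601.02923.

[Si] W. Sierpiński, Sur un problème de la théorie des relations, *Ann. Scuola Norm. Sup. Pisa* (2) 2 (1933), 285–287.

[To1] S. Todorcevic, Partitioning pairs of countable ordinals, *Acta Math.* 159 (1987), 261–294.

[To2] S. Todorcevic, Some partitions of three-dimensional combinatorial cubes, *J. Combin. Theory Ser. A* 68 (1994), 410–437.

[TZ] S. Todorcevic and J. Zhang, Stepping up to higher dimensions, arXiv:2611.35292.
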